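\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\CP{\mathbb{CP}}
\def\im{\mathop{\rm im}}
\newcommand{\stmt}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\medskip\noindent{\it Proof.}\ }

\begin{document}

\begin{center}
\fbox{\parbox{0.95\textwidth}{\centering\Large\bf\medskip
A Belyi theorem in contact and symplectic geometry:\\
branched coverings with a universal branch set\medskip}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Statement of the theorems}

A theorem of Giroux \cite{Gi02} presents every closed contact $3$-manifold as a branched covering of the standard sphere, and Casals and Etnyre \cite{CaEt19} showed that the branch link can be chosen once and for all. We prove that, in every dimension, closed contact manifolds are branched coverings of the standard sphere over a branch set that depends only on the dimension. The same holds for integral symplectic manifolds, with projective space in place of the sphere. One may compare Belyi's theorem \cite{Be79}, in which three points serve for all curves defined over number fields.

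In high dimension the branch locus is singular, so we must first say what a branched covering is. On $\C^m$ put $\lambda=\mathrm{Im}\sum\bar z_j\,dz_j$ and $\omega_0=\frac12d\lambda$. Fix $n\geq1$. Let $S$ be the unit sphere of $\C^{n+1}$, let $\alpha_0=\lambda|_S$, and let $\omega_{FS}$ be the Fubini--Study form of $\CP^n$ for which lines have area $1$. Contact structures are cooriented.

A {\it sheet} over a manifold $Y$ is a submanifold $Z\subset Y\times\C^N$, not necessarily closed, which is locally the zero set of a smooth submersion $G(y,w)$ with values in $\C^N$, {\it holomorphic in $w$}. Thus $\dim Z=\dim Y$. The {\it multiplicity} of a point $(y,w)\in Z$ is that of the zero $w$ of $G(y,\cdot)$. A smooth map $f:M\to Y$ is {\it of complex type} if its fibres are finite and if, locally and up to a diffeomorphism of the source, it is the projection of a sheet. Finite holomorphic maps between complex manifolds of the same dimension are examples, and so are smooth families of such maps.

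A {\it symplectic branched covering} is a map $f:X\to\CP^n$ of complex type, with $X$ closed, together with an almost complex structure $J$ on $X$ such that
$$f^*\omega_{FS}(v,Jv)>0\qquad\mbox{whenever }df(v)\neq0 .$$
This is the tameness condition of Gompf \cite{Go04}.

A {\it contact branched covering} is a map $f:M\to S$ of complex type, with $M$ closed, whose cone $\hat f(x,\rho)=\rho f(x)$ satisfies the same condition: $TM\oplus\R$ is given a complex structure $J$ such that, along $\rho=1$,
$$\hat f^*\omega_0(v,Jv)>0\qquad\mbox{whenever }d\hat f(v)\neq0 .$$
If $\gamma$ is a $1$-form with $d\gamma(v,Jv)>0$ on $\ker df\setminus0$, then $f^*\alpha_0+\varepsilon\gamma$ is a contact form for small $\varepsilon>0$. The isotopy class of its kernel depends on neither $\gamma$ nor $\varepsilon$ (see (\ref{induced})), and we call it the {\it induced} contact structure. For a smooth branch locus this is the usual construction of Geiges \cite{Ge97}; see also \cite{Gir20}.

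By a {\it polyhedron} in a closed manifold we mean a subcomplex of some topological triangulation. Here are the two main results.

\stmt{Contact Belyi theorem.}
{\it There is a polyhedron $B\subset S^{2n+1}$ of codimension at least $2$ with the following property. For every closed contact manifold $(M,\xi)$ of dimension $2n+1$, there is a contact branched covering $f:M\to S^{2n+1}$ whose critical values lie in $B$ and whose induced contact structure is isotopic to $\xi$.

Outside a closed subset of $M$ of codimension at least $4$, the map $f$ is either a local diffeomorphism or has the smooth local model $(z,u)\mapsto(z^2,u)$, $(z,u)\in\C\times\R^{2n-1}$, and the image of $\{z=0\}$ is a contact submanifold.}

\stmt{Symplectic Belyi theorem.}
{\it There is a polyhedron $B'\subset\CP^n$ of codimension at least $2$ with the following property. For every closed symplectic manifold $(X,\omega)$ of dimension $2n$ with integral class and every large integer $k$, there is a symplectic branched covering $f:X\to\CP^n$ whose critical values lie in $B'$, such that $f^*[\omega_{FS}]=k[\omega]$ and the forms $(1-\theta)f^*\omega_{FS}+\theta k\omega$, $0<\theta\leq1$, are symplectic.

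Outside a closed subset of $X$ of codimension at least $4$, the map $f$ is either a local diffeomorphism or has the smooth local model $(z,u)\mapsto(z^2,u)$, and the image of $\{z=0\}$ is a symplectic submanifold.}

\medskip
Both theorems come from one finiteness statement. An immersion is {\it carried} by a family of submanifolds if it maps a neighbourhood of each point onto an open subset of a member of the family. {\it Definable} means definable in the o-minimal structure $\R_{\rm an,exp}$; we use only the dimension theory and the triangulation theorem for such sets \cite{vdDMi96}. The circle acts on $S\times\C^n$ by scalar multiplication on both factors.

\stmt{Finiteness theorem.}
{\it There are two finite families $\mathcal Z$ and $\mathcal Z'$ of definable sheets in $S\times\C^n$, those of $\mathcal Z'$ invariant under the circle, with the following properties.

{\rm(i)} On each sheet, $\alpha_0+\lambda$ is a contact form. The points of multiplicity $\geq2$ form a set of dimension $\leq2n-1$, and those of multiplicity $\geq3$ a set of dimension $\leq 2n-3$.

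{\rm(ii)} Every closed contact manifold $(M,\xi)$ of dimension $2n+1$ has an immersion $(f,w):M\to S\times\C^n$, carried by $\mathcal Z$, such that $f$ is a contact branched covering whose induced structure is isotopic to $\xi$.

{\rm(iii)} For every closed symplectic manifold $(X,\omega)$ of dimension $2n$ with integral class and every large $k$, there is an immersion $X\to(S\times\C^n)/S^1$ carried by $\mathcal Z'/S^1$. Its projection $f:X\to\CP^n$ satisfies $f^*[\omega_{FS}]=k[\omega]$ and is a symplectic branched covering for an almost complex structure tamed by $\omega$.}

\medskip
These results compare with earlier ones as follows.

-- Alexander's construction \cite{Al20,Ra75} makes every closed oriented triangulated manifold a branched covering of the sphere over a fixed polyhedron. It takes no account of contact or symplectic structures. Finiteness statements for local pictures go back to Cooper and Thurston \cite{CoTh88}.

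-- In contact dimension above three, Donaldson's method \cite{Do96,Au97} has produced submanifolds \cite{IbMaPr00}, open books \cite{Gi02}, pencils \cite{Pr02} and generic linear systems \cite{Ma09}, and Mohsen \cite{Mo13} recast the contact theory as transversality along a real hypersurface. To our knowledge it was not known that contact manifolds of these dimensions are contact branched coverings of the sphere, even with a branch set depending on the manifold.

-- Auroux \cite{Au00} proved that integral symplectic $4$-manifolds are branched coverings of $\CP^2$, over a curve depending on $X$ and $k$, and he established the relevant transversality in all dimensions \cite{Au01}. The point of the symplectic theorem is that $B'$ depends on neither $X$ nor $k$. This appears to be new already in dimension four.

The sets $B$ and $B'$ are not explicit. We do not claim that they are submanifolds, since the branch loci of two sheets may coincide on an open set and then separate. In dimension three, \cite{Gi02} (three sheets) and \cite{CaEt19} (a link) are sharper than our theorem.

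The proof starts from the concentrated sections and discretizations of \cite{Do96,Mo13}, and uses compactness of rescaled limits as in \cite{Mo16}. The new step concerns the antiholomorphic error near the critical points. We do not seek normal forms there. We embed each local holomorphic model in $S\times\C^n$ and average the {\it equations} of the models, with a partition of unity that lives on the {\it target} $S$. The average is still holomorphic in $w$, and it can be formed from a finite stock of models. Fibrewise holomorphic structures have been used for other purposes by Donaldson and Smith \cite{DoSm03}.

\stmt{Plan of the article.}
Sections \ref{seccontact} and \ref{secsymp} deduce the two Belyi theorems from the finiteness theorem. Section \ref{secsymp} also gives a characterization of symplectic manifolds and shows that $B'$ cannot be complex. The rest of the article proves the finiteness theorem. Section \ref{secjets} describes the jets to be avoided, and Section \ref{secconstr} constructs a map that avoids them, with bounds depending only on $n$. Section \ref{secsheets} defines the sheets, and Section \ref{secstraight} pushes the map onto them.

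\section{Application to contact geometry}\label{seccontact}

\subsection{Immersions carried by sheets}\label{local}

\stmt{Proposition.}
Let $M$ be a closed manifold and $(f,w):M\to Y\times\C^N$ an immersion carried by sheets. Then $f$ is open and of complex type, and its critical points are the points of multiplicity $\geq2$. Near a point of multiplicity $2$, it has the form $(z,u)\mapsto(z^2,u)$ in suitable smooth coordinates.

\pf
A fibre of $f$ is compact, and $w$ identifies it locally with an analytic subset of an open set of $\C^N$. By the maximum principle, a point where $|w|$ attains its maximum on a connected component of the fibre is isolated. Hence the fibre is finite. An isolated zero of a holomorphic map $\C^N\to\C^N$ persists under perturbation, so $f$ is open. The kernel of $df$ is that of $\partial_wG$, which is nonzero exactly when the multiplicity is at least $2$.

At a point of multiplicity $2$, the map $\partial_wG$ has corank one, and the implicit function theorem eliminates $N-1$ of the variables $w$. We apply the Weierstrass preparation theorem to the remaining equation; its proof by contour integrals gives coefficients smooth in $y$. After a translation depending on $y$, the equation becomes $z^2=a(y)$. Since $G$ is a submersion, so is $a$ at the point considered. Complete $a$ to coordinates $(a,u)$ on $Y$. Then $(z,u)$ are coordinates on the sheet.

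\subsection{The induced contact structure}\label{induced}

\stmt{Proposition.}
Let $(f,J)$ be a contact branched covering. Then $\ker df$ is $J$-invariant, and there are $1$-forms $\gamma$ with $d\gamma(v,Jv)>0$ on $\ker df\setminus0$. For each of them, $f^*\alpha_0+\varepsilon\gamma$ is a contact form for small $\varepsilon>0$, and the isotopy class of its kernel does not depend on $\gamma$ or $\varepsilon$. Where $f$ has the model $(z^2,u)$, the image of $\{z=0\}$ is a contact submanifold of $S$.

\pf
We follow the argument of Thurston and Gompf \cite{Go04}. We have $\ker d\hat f=\ker df$. If $v$ lay in this kernel and $Jv$ did not, the tameness inequality would fail for $Jv$. So the kernel is $J$-invariant.

For $y\in S$, choose a $1$-form with the required property at the finitely many points of $f^{-1}(y)$. By compactness it has this property over a neighbourhood of $y$. Glue these forms with a partition of unity pulled back from $S$. The differentials of the partition vanish on $\ker df$, so the property is preserved.

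A $1$-form $\beta$ on $M$ is a contact form if and only if $d(\rho^2\beta)$ is nondegenerate. Along $\rho=1$ we have
$$d\big(\rho^2(f^*\alpha_0+\varepsilon\gamma)\big)=2\hat f^*\omega_0+\varepsilon\,d(\rho^2\gamma).$$
On pairs $(v,Jv)$, the first term is nonnegative and vanishes only for $v\in\ker df$, where the second is positive. By compactness the sum tames $J$ for small $\varepsilon$. The admissible $\gamma$ form a convex set, so Gray's theorem gives the uniqueness.

Finally, tameness implies that $\im d\hat f$ is a symplectic subspace of $\C^{n+1}$. Along $\{z=0\}$ this subspace is the tangent space of the cone over the image of $\{z=0\}$.

\subsection{Proof of the contact Belyi theorem}\label{proofcontact}

Let $B$ be the closure of the projection to $S$ of all points of multiplicity $\geq2$ of all sheets of $\mathcal Z$. By (i) it is a compact definable set of dimension $\leq2n-1$, hence a polyhedron. Given $(M,\xi)$, take the map $f$ of (ii). By Proposition (\ref{local}), its critical values lie in $B$. The points of multiplicity $\geq3$ form a closed subset of $M$, of dimension $\leq2n-3$ by (i). Propositions (\ref{local}) and (\ref{induced}) describe $f$ at all other points.

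\section{Application to symplectic geometry}\label{secsymp}

\subsection{Proof of the symplectic Belyi theorem}

Over each affine chart of $\CP^n$, the quotient by the circle of a sheet of $\mathcal Z'$ is a sheet, and Proposition (\ref{local}) applies with the same proof. Define $B'$ as in (\ref{proofcontact}) from these quotients. It has dimension $\leq2n-2$. Take $f$ and $J$ from (iii). For $0<\theta\leq1$, the form $(1-\theta)f^*\omega_{FS}+\theta k\omega$ tames $J$, so it is symplectic. The image of $df$ is a symplectic subspace at every point. The remaining assertions follow as in (\ref{proofcontact}).

\subsection{A finite characterization of symplectic manifolds}

\stmt{Corollary.}
There are finitely many (non-closed) symplectic submanifolds of $\CP^{2n}$, of dimension $2n$, such that a closed $2n$-manifold admits a symplectic form if and only if it has an immersion in $\CP^{2n}$ carried by them.

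\pf
The quotient $(S\times\C^n)/S^1$ is an open subset of $\CP^{2n}$, and $(\alpha_0+\lambda)/(1+|w|^2)$ is the standard connection form above it. By (i), the members of $\mathcal Z'/S^1$ are therefore symplectic submanifolds, and any manifold carried by them is symplectic. Conversely, a symplectic form can be perturbed and rescaled to have integral class, and then (iii) applies.

\subsection{The branch set cannot be complex}

Let $n\geq2$, and suppose that $B'$ were contained in a complex hypersurface $H$. The finite covering $X\setminus f^{-1}(H)\to\CP^n\setminus H$ extends to a normal projective variety by the Grauert--Remmert theorem. The set $f^{-1}(H)$ has codimension $2$, so this variety is homeomorphic to $X$, by uniqueness of the completion of a covering \cite{Fo57}. The first Betti number of a normal projective variety is even. This fails when $X$ is the product of the Kodaira--Thurston manifold with $\CP^{n-2}$. So the symplectic theorem has no version with a complex branch set.

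\section{The jets to be avoided}\label{secjets}

\subsection{Multiplicity and codimension}\label{tougeron}

Let $\mathcal O$ be the ring of holomorphic germs at $0\in\C^n$ and $\mathfrak m$ its maximal ideal. The multiplicity of a germ $g:(\C^n,0)\to(\C^n,0)$ is $\dim\mathcal O/(g)$. In the space of $r$-jets of such germs, let $\mathcal W_r$ be the algebraic set defined by $\dim\mathcal O/((g)+\mathfrak m^{r+1})>r$. The following lemma is due to Tougeron \cite{To72}.

\stmt{Lemma.}
A germ has multiplicity $\leq r$ if and only if its $r$-jet is not in $\mathcal W_r$. The complex codimension of $\mathcal W_r$ equals $1$ for $r=1$, is at least $2$ for $r=2$, and is unbounded as $r\to\infty$.

\pf
If the jet is not in $\mathcal W_r$, two consecutive ideals among the $(g)+\mathfrak m^j$, $0\leq j\leq r+1$, coincide. By Nakayama's lemma $\mathfrak m^r\subset(g)$, so the multiplicity is at most $r$. The converse is clear.

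The set $\mathcal W_1$ is the irreducible hypersurface $\det dg(0)=0$. The set $\mathcal W_2$ lies above it and does not contain $(z_1^2,z_2,\dots,z_n)$, so it has codimension at least $2$.

Put $r'=(r+1)^n$. The set $\mathcal W_{r'}$ lies above $\mathcal W_r$. If $g$ is a polynomial map of degree $\leq r$, then $g+(z_1^{r+1},\dots,z_n^{r+1})$ has no zero at infinity, so its multiplicity is at most $r'$ by B\'ezout's theorem. Hence $\mathcal W_{r'}$ contains no irreducible component of the preimage of $\mathcal W_r$, and its codimension is strictly larger.

\subsection{The set $\Sigma$}\label{sigma}

Fix $r$ such that $\mathcal W_r$ has codimension at least $n+1$. Let $\mathcal P$ be the space of polynomial maps of degree $\leq r$ from $\C^n$ to $\C^{2n+1}=\C^{n+1}\times\C^n$. The $r$-jet of a holomorphic map $F=(F',F'')$ at a point $\zeta$ is regarded as an element of $\mathcal P$.

\stmt{Proposition.}
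There is an algebraic set $\Sigma\subset\mathcal P$ of complex codimension at least $n+1$, invariant under $\C^*$, such that if the $r$-jet of $F$ at $\zeta$ is not in $\Sigma$, then:

(a) $F'(\zeta)\neq0$;

(b) the map $[F]$ with values in $\CP^{2n}$ is an immersion at $\zeta$;

(c) the point $\zeta$ is isolated in its fibre for the map $[F']$ with values in $\CP^n$.

\pf
Condition (a) fails in codimension $n+1$. So does the condition that the $(2n+1)\times(n+1)$ matrix $(F,\partial_1F,\dots,\partial_nF)$ have rank $n+1$, which implies (b). On the set of jets where a given component $F'_i$ does not vanish, the jet of $(F'_j/F'_i)_{j\neq i}$ minus its constant term depends submersively on the jet of $F$. So the preimage of $\mathcal W_r$ has codimension at least $n+1$. Let $\Sigma$ be the union of the first two sets and of the Zariski closures of these preimages.

\section{Construction of an approximately holomorphic map}\label{secconstr}

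Until (\ref{conclsymp}) we treat the contact case. Fix a contact form $\alpha$ for $\xi$ and a complex structure $J_0$ on $\xi$ compatible with $d\alpha$. Let $d_k$ be $\sqrt k$ times the distance of the metric $\alpha^2+\frac12d\alpha(\cdot,J_0\cdot)$.

\medskip
Convention. In this section, $C$ is a constant that depends only on $n$ and on the order of the derivatives being estimated. The symbol $o(1)$ denotes a quantity that tends to $0$ as $k\to\infty$, uniformly in all points and coefficients, at a rate that may depend on $(M,\alpha,J_0)$. The meaning of ``$k$ large'' may also depend on these data.

\subsection{Concentrated functions}

For each $x\in M$ choose coordinates $(z,t)\in\C^n\times\R$ centred at $x$, in which $\alpha=dt+\lambda(z)$ and $J_0=i$ at the origin. We can take these charts of a fixed size and, together with their inverses, in a $C^\infty$-bounded family. Indeed, cover $M$ by finitely many Darboux charts for $\alpha$, and compose them with Heisenberg translations and linear symplectic maps. The {\it rescaled coordinates} at $x$ are $(\zeta,u)=\sqrt k\,(z,t)$. Put $Q=\{|\zeta|\leq3,\ |u|\leq3\}$.

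Let $\Lambda\subset M$ be a maximal set of points at mutual $d_k$-distances $\geq1$. For large $k$, a comparison of volumes shows that a $d_k$-ball of radius $R\leq3k^{1/10}$ contains at most $C(1+R)^{2n+1}$ points of $\Lambda$.

Fix a smooth function $\beta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $x\in\Lambda$ and $c\in\mathcal P$, define a map $M\to\C^{2n+1}$ by the following formula in the coordinates at $x$:
$$\sigma_{x,c}=\beta\big(k^{-1/10}|(\zeta,u)|\big)\;c(\zeta)\,\exp\Big(ikt-\tfrac12|\zeta|^2-\tfrac12u^2\Big).$$

\subsection{Change of chart}\label{change}

Let $x,x'\in\Lambda$ and $d=d_k(x,x')$. Primes denote the coordinates at $x'$. For large $k$, the function $\sigma_{x,c}$ vanishes on the box $Q$ at $x'$ unless $d\leq3k^{1/10}$.

\stmt{Lemma.}
If $d\leq3k^{1/10}$, there is a map $H_{x,x',c}(\zeta',u')$, linear in $c$ and holomorphic in $\zeta'$, such that for $|c|\leq1$ and every $m$,
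$$\|H_{x,x',c}\|_{C^m(Q)}\leq Ce^{-d^2/4},\qquad
\big\|\sigma_{x,c}\,e^{-ikt'+|\zeta'|^2/2}-H_{x,x',c}\big\|_{C^m(Q)}\leq o(1)\,e^{-d^2/4}.$$
Moreover $H_{x,x,c}=c(\zeta)e^{-u^2/2}$.

\pf
The change of chart preserves $dt+\lambda$. It therefore has the form $z=A(z')$, $t=t'+h(z')$, with $A$ symplectic and $dh=\lambda-A^*\lambda$. Let $(b,v)$ be the rescaled coordinates of $x'$ in the chart at $x$, so that $|(b,v)|=(1+o(1))d$.

The symplectic matrix $dA(0)$ commutes with $i$ up to an error of order $d/\sqrt k$. So it is within a distance of that order from a unitary matrix $U$. In $C^m(Q)$ we obtain
$$\zeta=b+U\zeta'+e_1,\qquad kt=kt'+\sqrt k\,v-\mathrm{Im}(\bar b\cdot U\zeta')+e_2,\qquad u=u'+v+e_3 .$$
Here $e_1$ and $e_3$ are of order $(1+d)/\sqrt k$ and $e_2$ is of order $(1+d)^2/\sqrt k$, with constants depending on $M$. The second formula comes from integrating $d(kh)=\lambda(\zeta')-\lambda(\zeta)$.

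Up to an error of order $(1+d)^2/\sqrt k=o(1)$, the exponent of $\sigma_{x,c}\,e^{-ikt'+|\zeta'|^2/2}$ is thus that of
$$H_{x,x',c}=c(b+U\zeta')\exp\Big(i\sqrt k\,v-\bar b\cdot U\zeta'-\tfrac12|b|^2-\tfrac12(u'+v)^2\Big).$$
The Gaussian factor absorbs all factors that are polynomial or exponential in $d$, which gives both estimates. The cut-off differs from $1$ on $Q$ only when $d\geq\frac12k^{1/10}$. In that case both terms are already bounded by $o(1)e^{-d^2/4}$.

\subsection{Avoiding $\Sigma$}\label{avoid}

As in \cite{Au02}, a volume estimate is enough, because the set to be avoided has large codimension. In place of Donaldson's iteration we use the local lemma of Erd\H os and Lov\'asz \cite{ErLo75}: if each of finitely many events has probability at most $p$ and is independent of the family formed by all but at most $D$ of the others, and if $ep(D+1)\leq1$, then with positive probability none of them occurs.

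\stmt{Proposition.}
There is $\eta>0$, depending only on $n$, such that for large $k$ there exist a smooth map $s:M\to\C^{2n+1}$ and, for each $x\in\Lambda$, a map $F_x(\zeta,u)$ on $Q$, holomorphic in $\zeta$, with the following properties.

(1) $\|F_x\|_{C^m(Q)}\leq C$, and $s\,e^{-ikt+|\zeta|^2/2}=F_x+o(1)$ in $C^3(Q)$, in the coordinates at $x$.

(2) For $|\zeta|\leq2$ and $|u|\leq2$, the $r$-jet of $F_x(\cdot,u)$ at $\zeta$ is at distance at least $\eta$ from $\Sigma$.

\pf
Choose the $c_x$, $x\in\Lambda$, independently and uniformly in the unit ball of $\mathcal P$. Put
$$s=\sum_x\sigma_{x,c_x},\qquad F_{x'}=\sum_{d_k(x,x')\leq3k^{1/10}}H_{x,x',c_x}.$$
Property (1) holds for every choice, by Lemma (\ref{change}) and the bound on the number of points of $\Lambda$ in a ball.

Let $R\geq1$ and put $2\eta=R^{-2n-2}$. Let $F^R_{x'}$ be the part of the sum where $d_k(x,x')\leq R$. Consider the event that the $r$-jet of $F^R_{x'}$ comes within $2\eta$ of $\Sigma$ at some point with $|\zeta|,|u|\leq2$. It is independent of the family formed by all but $CR^{2n+1}$ of the other events.

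To estimate its probability, fix all coefficients except $c_{x'}$. At a given point $(\zeta,u)$, the jet is a bounded affine function of $c_{x'}$, whose linear part is invertible with bounded inverse. The set $\Sigma$ has real codimension at least $2n+2$, so its $C\eta$-neighbourhood has volume at most $C\eta^{2n+2}$ in a fixed ball \cite{Wo93}. The jet is $C$-Lipschitz in $(\zeta,u)$, so it suffices to test it, with $C\eta$ in place of $2\eta$, at $C\eta^{-2n-1}$ points. The probability is therefore at most $C\eta$.

None of these constants depends on $R$. Choose $R$, depending only on $n$, so large that the local lemma applies and that
$$\|F_{x'}-F^R_{x'}\|_{C^r(Q)}\leq Ce^{-R^2/8}$$
changes the jets by at most $\eta$. Any outcome in which no event occurs satisfies (2).

\subsection{The models}\label{models}

Let $C_0$ be the uniform bound on $|F_x|$ in (1). A {\it model} is a pair $(F,\zeta_0)$, where $|\zeta_0|\leq\frac32$ and $F=(F',F'')$ is a holomorphic map on the ball $|\zeta|<3$, bounded by $C_0$, whose $r$-jets at the points $|\zeta|\leq2$ are at distance at least $\eta$ from $\Sigma$. The models form a compact space, which depends only on $n$. We measure distances in it by $|\zeta_0-\tilde\zeta_0|+\sup_{|\zeta|\leq5/2}|F-\tilde F|$. A model defines a map with values in $S\times\C^n$:
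$$m(\zeta,\tau)=e^{i\tau}\,\frac{F(\zeta)}{|F'(\zeta)|}\qquad\mbox{on}\qquad\Pi=\big\{|\zeta-\zeta_0|\leq\tfrac12,\ |\tau|\leq\tfrac12\big\}.$$
By Proposition (\ref{sigma}), $m$ is an immersion, and its projection to $S$ has finite fibres.

\stmt{Proposition.}
Write $s=(s',s'')$. For large $k$, the map $\Phi_0=(f_0,w_0)=s/|s'|$ from $M$ to $S\times\C^n$ is well defined. Every point of $M$ has a model $(F,\zeta_0)$ and a chart with domain $\Pi$, in which it is the point $(\zeta_0,0)$, such that
$$k\alpha=d\tau+\lambda(\zeta),\qquad\Phi_0=m+o(1)\ \mbox{ in }C^3(\Pi).$$

\pf
The point is at $d_k$-distance at most $1$ from some $x\in\Lambda$. Its rescaled coordinates $(\zeta_0,u_0)$ at $x$ have norm at most $\frac32$. Put $\tau=\sqrt k\,(u-u_0)$ and $F=e^{i\sqrt ku_0}F_x(\cdot,u_0)$. Since $u=u_0+\tau/\sqrt k$, Proposition (\ref{avoid}) gives $s=e^{i\tau-|\zeta|^2/2}F(\zeta)+o(1)$ in $C^3(\Pi)$. Finally, $|F'|$ is bounded below by (2).

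\medskip
From now on, ``the chart at $x$'' means this chart. First derivatives are measured with the metric $(k\alpha)^2+\frac k2d\alpha(\cdot,J_0\cdot)$. For large $k$ it is equivalent to the Euclidean metric in all these charts, with constants depending only on $n$.

\section{Construction of finitely many sheets}\label{secsheets}

Points of $\C^{2n+1}=\C^{n+1}\times\C^n$ are written $(y,w)$.

\subsection{The equation of a model}\label{equation}

Let $a=(F,\zeta_0)$ be a model and $q=m(\zeta_0,0)$. Let $T$ be the span of $F(\zeta_0)$ and of the $\partial_jF(\zeta_0)$. It has dimension $n+1$. Let $p_a$ be the orthogonal projector onto $T^\perp$, which has rank $n$.

Near the line $\C q$, the complex cone parametrized by $\mu F(\zeta)$, with $\zeta$ near $\zeta_0$, is the graph of a holomorphic map $h$ from an open cone of $T$ to $T^\perp$. This map is homogeneous of degree one, and $dh(q)=0$. Put
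$$G_a(v)=p_av-h(v-p_av).$$
The map $G_a$ is holomorphic and homogeneous of degree one on the cone $D_a$ over a ball centred at $[q]\in\CP^{2n}$. It satisfies
$$dG_a(q)=p_a,\qquad G_a\circ m=0\ \mbox{ for $\zeta$ near }\zeta_0 .$$
By compactness, the radius of the ball, the size of the neighbourhood of $\zeta_0$ and the bounds on the derivatives of $G_a$ can be taken to depend only on $n$. After halving the radius, $G_a$ is definable.

\subsection{Small components}\label{small}

\stmt{Lemma.}
For $0<\kappa<\frac12$ there is $\ell>0$, depending only on $n$ and $\kappa$, such that the following holds for large $k$. Let $V\subset S$ be an open ball of radius $3\ell$, let $\mathcal C$ be a connected component of $f_0^{-1}(V)$, and let $x\in\mathcal C$. Then $\mathcal C$ lies in the ball of radius $\kappa$ about $x$ in the chart at $x$.

\pf
Consider a model and a path in $\Pi$ from $(\zeta_0,0)$ to a point at distance $\kappa$ from it. We claim that the image of the path in $S$ has diameter greater than $8\ell$, for some $\ell>0$ independent of the model and of the path. Otherwise, take a sequence for which these diameters tend to $0$. A subsequence of the models converges, and the paths converge in the Hausdorff topology. The limit is a connected set with more than one point, contained in a fibre of the projection to $S$ of the limit model. This is impossible, since these fibres are finite.

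For large $k$, the map $f_0$ is within $\ell$ of its models. So a path in $\mathcal C$ starting from $x$ cannot leave the ball of radius $\kappa$.

\subsection{Some linear algebra}\label{linalg}

Let $\Gamma$ be a real linear map from $\C^{n+1}\times\C^n$ to a complex vector space of dimension $n$, which is complex linear on the second factor. Write $\Gamma=\Gamma'+\Gamma''$, with $\Gamma'$ complex linear and $\Gamma''$ antilinear. If $\Gamma'$ is onto, let $R$ be its right inverse with values in $(\ker\Gamma')^\perp$, and put $K=R\Gamma''$. We call $\Gamma$ {\it almost complex linear} if $\Gamma'$ is onto and $\|K\|<\frac1{10}$.

\stmt{Lemma.}
Suppose that $\Gamma$ is almost complex linear. Then $\Gamma$ is onto, and $J=(1+K)^{-1}\,i\,(1+K)$ is a complex structure that preserves $\ker\Gamma$. If $v=(\dot y,\dot w)$ and $Jv=(\dot y',\dot w')$, then
$$|Jv-iv|\leq\tfrac{20}9|Kv|\leq\tfrac14|\dot y|,\qquad\omega_0(\dot y,\dot y')\geq\tfrac34|\dot y|^2 ,$$
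and the form $\omega_0\oplus\varepsilon\omega_0$ tames $J$ for every $\varepsilon\in(0,1]$.

\pf
We have $\Gamma=\Gamma'(1+K)$, which gives the first assertions. Since $K$ is antilinear, $J-i=2(1+K)^{-1}iK$. Since $K$ vanishes on the second factor, $|Kv|\leq|\dot y|/10$. This gives the two inequalities. Finally, for $v\neq0$,
$$\omega_0(\dot y,\dot y')+\varepsilon\omega_0(\dot w,\dot w')\geq\tfrac34|\dot y|^2+\varepsilon|\dot w|^2-\tfrac\varepsilon4|\dot y||\dot w|>0 .$$

\subsection{The family of sheets}\label{family}

The construction depends on two small numbers $\kappa$ and $\delta$, which will be fixed in (\ref{push}) in terms of $n$ alone. We make three choices.

-- Let $\ell$ be given by Lemma (\ref{small}). Choose finitely many points $y_j\in S$ and a smooth definable partition of unity $(\chi_j)$ on $S$, with $\chi_j$ supported in the open ball of centre $y_j$ and radius $2\ell$. It can be built from the function $e^{-1/t}$. Extend each $\chi_j$ to $\C^{n+1}\setminus0$ so that it is constant on real rays.

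-- Choose a finite set $\mathcal A$ of models such that every model is within $\delta$ of an element of $\mathcal A$.

-- Let $\Psi$ be the finite-dimensional space of maps
$$\psi(y,w)=\psi_0(y)+\psi_1(w)+|y|^{-2}\psi_2(\bar y,w,w)$$
with values in $\C^{2n+1}$, where the $\psi_i$ are complex multilinear. These maps are homogeneous of degree one under $\C^*$. For fixed $y\neq0$ they give all polynomial maps of degree $\leq2$ in $w$. Choose $\psi\in\Psi$ of norm at most $\delta$, generic in the sense of the proposition below.

A {\it labelling} ${\bf a}=(a_j)$ assigns a model $a_j\in\mathcal A$ to each index $j$. There are finitely many labellings. Let $\Omega_{\bf a}$ be the open set of points $(y,w)$, $y\neq0$, such that:

(a) $(y,w)\in D_{a_j}$ for every $j$ with $y\in\mathrm{supp}\,\chi_j$;

(b) the Hermitian matrix $\sum\chi_j(y)p_{a_j}$ has $n$ eigenvalues greater than $\frac12$ and $n+1$ eigenvalues less than $\frac12$.

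Let $P_{\bf a}(y)$ be the spectral projector for the $n$ large eigenvalues. On $\Omega_{\bf a}$ put
$$E_{\bf a}(y,w)=P_{\bf a}(y)\Big(\sum_j\chi_j(y)\,G_{a_j}(y,w)+\psi(y,w)\Big).$$
This is a smooth section of the rank $n$ bundle $\im P_{\bf a}$. It is homogeneous of degree one under positive scalars. It is {\it holomorphic in $w$}, because $\chi_j$ and $P_{\bf a}$ depend only on $y$. At a zero, $dE_{\bf a}$ takes its values in $\im P_{\bf a}$.

Let $Z_{\bf a}$ be the set of zeros of $E_{\bf a}$ in $S\times\C^n$ at which $dE_{\bf a}$ is almost complex linear. Let $\mathcal Z$ be the family of all the $Z_{\bf a}$.

\stmt{Proposition.}
Each $Z_{\bf a}$ is a definable sheet, on which $\alpha_0+\varepsilon\lambda$ is a contact form for all $\varepsilon\in(0,1]$. For $\psi$ outside a set of measure zero, $\mathcal Z$ satisfies (i).

\pf
In a local frame of $\im P_{\bf a}$ depending only on $y$, the section $E_{\bf a}$ is a map to $\C^n$, holomorphic in $w$. By Lemma (\ref{linalg}) it is a submersion along $Z_{\bf a}$. It remains one on $S\times\C^n$, since the radial direction lies in its kernel. The same lemma shows that $\omega_0\oplus\varepsilon\omega_0$ is nondegenerate on the cone over $Z_{\bf a}$. This means that $\alpha_0+\varepsilon\lambda$ is a contact form. All the ingredients are definable.

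Now let $\psi$ vary. At each point, the $2$-jet of $E_{\bf a}$ with respect to $w$ is a surjective affine function of $\psi$. By Lemma (\ref{tougeron}), the triples $(y,w,\psi)$ for which $w$ is a zero of multiplicity $\geq2$ form a set of real codimension at least $2n+2$ in $(S\times\C^n)\times\Psi$. For multiplicity $\geq3$, the codimension is at least $2n+4$. These sets are definable, and $S\times\C^n$ has dimension $4n+1$. So for almost every $\psi$ their fibres have dimensions at most $2n-1$ and $2n-3$. This holds for all labellings at once, since there are finitely many.

\section{The straightening process}\label{secstraight}

\subsection{Pushing $\Phi_0$ onto the sheets}\label{push}

In this section, the constants in $O(\kappa)$ depend only on $n$. Those in $O(\delta)$ may also depend on $\kappa$, on $\ell$ and on the partition of unity, but not on $\mathcal A$, $M$ or $k$. We choose $\kappa$ small, then $\delta$ small, and finally $k$ so large that $\Phi_0$ is within $\delta$ of its models in $C^3$. Thus $\kappa$, $\delta$ and $\mathcal Z$ depend only on $n$.

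\stmt{Proposition.}
There are an immersion $\Phi=(f,w):M\to S\times\C^n$ and, for each $x\in M$, a labelling ${\bf a}(x)$, such that:

(1) $\Phi=\Phi_0+O(\delta)$ in the $C^1$ norm;

(2) $\Phi(x)\in Z_{{\bf a}(x)}$, and the operator $K$ of $dE_{{\bf a}(x)}$ at this point is $O(\delta)$;

(3) for $x'$ close to $x$, the equations $E_{{\bf a}(x')}$ and $E_{{\bf a}(x)}$ coincide near $\Phi(x)$.

In particular, $\Phi$ is carried by $\mathcal Z$.

\pf
{\it Choice of the labellings.}
Let $V_j\subset S$ be the open ball of centre $y_j$ and radius $3\ell$. In each component $\mathcal C$ of $f_0^{-1}(V_j)$ choose a point, and choose a model $a(j,\mathcal C)\in\mathcal A$ within $\delta$ of the model of that point.

Call $j$ {\it active} at $x$ if $f_0(x)\in V_j$. For active $j$, let $a_j(x)=a(j,\mathcal C)$, where $\mathcal C$ is the component containing $x$. For the other $j$, choose $a_j(x)$ arbitrarily.

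If $j$ is not active at $x$, the support of $\chi_j$ misses the ball of radius $\ell$ about $f_0(x)$. If $j$ is active at $x$, then $a_j(x')=a_j(x)$ for $x'$ near $x$. So, near $\Phi_0(x)$ and above the ball of radius $\ell/2$ about $f_0(x)$, the equation $E_{{\bf a}(x')}$ does not depend on $x'$ for $x'$ close to $x$.

\smallskip
{\it Estimates.}
Let $\nu_x\subset\C^{2n+1}$ be the real orthogonal complement of $\im d\Phi_0(x)\oplus\R\Phi_0(x)$, and let $\pi_x$ be the orthogonal projector onto it. This space has real dimension $2n$, and in the charts it has bounded derivatives up to order two.

Let $j$ be active at $x$, and write $a=a_j(x)$. By Lemma (\ref{small}), $x$ is within $\kappa$ of the chosen point of its component, in the chart at that point. In this chart, $\Phi_0$ is $O(\delta)$-close in $C^3$ to the map of the model $a$. By (\ref{equation}), for small $\kappa$ a neighbourhood of $\Phi_0(x)$ of fixed size lies in $D_a$, and
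\begin{equation}\label{est}
\begin{gathered}
p_a=\pi_x+O(\kappa)+O(\delta),\qquad dG_a(\Phi_0(x))=\pi_x+O(\kappa)+O(\delta),\\
|G_a\circ\Phi_0|(x)+|d(G_a\circ\Phi_0)|(x)=O(\delta).
\end{gathered}
\end{equation}
Choose $\kappa$, and then $\delta$, so that the errors in the first line are very small, say below $1/100$. Then $\Omega_{{\bf a}(x)}$ contains a ball about $\Phi_0(x)$ whose radius depends only on $n$ and $\ell$. On this ball $P=P_{{\bf a}(x)}$ is within $\frac1{10}$ of $\pi_x$. In particular $\pi_x$ is injective on $\im P$.

Differentiate $E=E_{{\bf a}(x)}$ at $\Phi_0(x)$. The derivatives of $\chi_j$ and of $P$ may be large, but they are multiplied by the values of the $G_{a_j}$ and of $\psi$, which are $O(\delta)$. Hence
\begin{equation}\label{diff}
dE=P\sum_j\chi_j\,dG_{a_j}+O(\delta).
\end{equation}
The same formula holds at every point within $O(\delta)$ of $\Phi_0(x)$. Its main term is complex linear and within $\frac14$ of both $\pi_x$ and $P$.

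\smallskip
{\it The perturbation.}
For small $v\in\nu_x$, the equation $E_{{\bf a}(x)}(\Phi_0(x)+v)=0$ is equivalent to
$$h(x,v):=\pi_xE_{{\bf a}(x)}(\Phi_0(x)+v)=0 .$$
By the first step, $h$ is a smooth fibre-preserving map from a neighbourhood of the zero section of $\nu$ to $\nu$. Its $C^2$ bounds in the charts do not depend on $\delta$, $M$ or $k$. By (\ref{est}), $h(\cdot,0)$ is $O(\delta)$ in $C^1$. By (\ref{diff}), $\partial_vh(x,0)$ is within $\frac12$ of the identity.

For small $\delta$, the implicit function theorem therefore gives a unique small solution $v(x)$. It is smooth and is $O(\delta)$ in $C^1$. Let $\Phi(x)$ be the positive multiple of $\Phi_0(x)+v(x)$ that lies in $S\times\C^n$. Then (1) and (3) hold. The map $\Phi$ is an immersion, because the maps of the models form a compact family of immersions.

By homogeneity, $\Phi(x)$ is a zero of $E_{{\bf a}(x)}$. At this zero, (\ref{diff}) shows that the antilinear part of $dE$ is $O(\delta)$, and that its complex linear part has a right inverse of norm at most $2$. This proves (2).

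\subsection{Conclusion in the contact case}

Property (i) was proved in (\ref{family}). We prove (ii) for the immersion $\Phi=(f,w)$ of (\ref{push}).

By Proposition (\ref{local}), $f$ is of complex type. The differential of the cone over $\Phi$ identifies $T_xM\oplus\R$ with the kernel of $dE_{{\bf a}(x)}$ at $\Phi(x)$. Lemma (\ref{linalg}) puts a complex structure $J$ on this space, and $J$ is smooth in $x$ by (3). The inequality $\omega_0(\dot y,\dot y')\geq\frac34|\dot y|^2$ says that $(f,J)$ is a contact branched covering.

On $\ker df$ we have $\dot y=0$, so $J=i$ there. Hence $\gamma=w^*\lambda$ is admissible in Proposition (\ref{induced}). The forms $f^*\alpha_0+\varepsilon w^*\lambda$ are contact forms for all $\varepsilon\in(0,1]$, by Proposition (\ref{family}). So the induced structure is isotopic to the kernel of $\Phi^*\Theta$, where
$$\Theta=\frac{\alpha_0+\lambda}{1+|w|^2}.$$

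It remains to compare $\Phi^*\Theta$ with $\alpha$. For a model we have
$$m^*\Theta=d\tau+\frac{\mathrm{Im}(\bar F\cdot dF)}{|F|^2}.$$
Its differential is a positive multiple of the pull-back of the Fubini--Study form by the holomorphic immersion $[F]$. It is thus a positive $(1,1)$-form in $\zeta$, and so is $d\lambda(\zeta)$. Consequently the forms
$$(1-\theta)\,m^*\Theta+\theta\,(d\tau+\lambda(\zeta)),\qquad0\leq\theta\leq1,$$
are contact forms, with a margin that is uniform over the compact space of models.

The forms $\Phi^*\Theta$ and $\Phi^*d\Theta$ depend only on the $1$-jet of $\Phi$, which is within $O(\delta)$ of that of $m$. So for small $\delta$ the forms $(1-\theta)\Phi^*\Theta+\theta k\alpha$ are contact forms on $M$. Gray's theorem shows that the induced structure is isotopic to $\xi$. This proves (ii).

\subsection{Conclusion in the symplectic case}\label{conclsymp}

Let $M\to X$ be a circle bundle with a connection form $\alpha$ whose Reeb flow has period $2\pi$, such that $d\alpha$ is the pull-back of $2\pi\omega$. Let $J_0$ be an $\omega$-compatible almost complex structure. Call a map from $M$ to $\C^{2n+1}$ {\it equivariant} if the Reeb flow at time $t$ multiplies it by $e^{ikt}$. We repeat the construction equivariantly, with three changes.

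-- In Section \ref{secconstr}, the charts are lifts of Darboux charts of $X$, with $t\in\R/2\pi\mathbb Z$. The set $\Lambda$ lies in $X$, and the variable $u$ is deleted throughout. The functions
$$\sigma_{x,c}=\beta(k^{-1/10}|\zeta|)\,c(\zeta)\,e^{ikt-|\zeta|^2/2}$$
are equivariant. The estimates are unchanged, except that there is one variable fewer and that the constant phase in (\ref{change}) is $kh(0)$. So $\Phi_0$ is equivariant and is close to a model along the whole of each orbit.

-- In (\ref{small}) and (\ref{push}), the balls $V_j$ are taken in $\CP^n$ and the components $\mathcal C$ in $X$. Lemma (\ref{small}) still holds, because $[F']$ has finite fibres.

-- In (\ref{family}), the $\chi_j$ are pulled back from $\CP^n$. Each $E_{\bf a}$ is then homogeneous of degree one under $\C^*$. The resulting sheets form the family $\mathcal Z'$. They are invariant under the circle and satisfy (i) by the same proof.

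The solution $v(x)$ in (\ref{push}) is unique, so $\Phi$ is equivariant. It descends to an immersion of $X$ carried by $\mathcal Z'/S^1$, whose projection $f:X\to\CP^n$ is of complex type. The forms $k\alpha$ and $\Phi^*\alpha_0$ are invariant, and both take the value $k$ on the Reeb field. Their difference therefore descends to $X$. Since $d\alpha_0$ is the pull-back of $2\pi\omega_{FS}$, we obtain $f^*[\omega_{FS}]=k[\omega]$.

It remains to produce the almost complex structure. At a point $q=(y,w)$ of a sheet, homogeneity under $\C^*$ shows that $dE_{\bf a}$ vanishes on the complex line $\C q$. So do its antilinear part and $K$. Hence $J$ preserves $\C q$ and descends to $\ker dE_{\bf a}/\C q$. By equivariance, this defines an almost complex structure $J$ on $X$.

The operator $K$ vanishes on $\C q$ and on the second factor, hence on $\C y\times\C^n$. In Lemma (\ref{linalg}) we may therefore replace $\dot y$ and $\dot y'$ by their components orthogonal to $\C y$. This gives $f^*\omega_{FS}(v,Jv)>0$ whenever $df(v)\neq0$.

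Finally, $K=O(\delta)$ and $\Phi$ is $C^1$-close to its models. So in each chart $J$ is within $O(\delta)$ of the standard structure in the variable $\zeta$. In these charts $k\omega=\frac1{2\pi}d\lambda(\zeta)$, so $\omega$ tames $J$. This proves (iii) and completes the proof of the finiteness theorem.

\end{document}
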